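\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Con}{\mathscr C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\newcommand{\ovl}{\overline}
\newcommand{\U}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\mathsf p}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Vacuum metrics below the exponent three]
{Vacuum metrics below the Sobolev exponent three:
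weak limits and failure of the Vlasov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burnett's conjecture asserts that a uniform limit of vacuum spacetimes with
uniformly bounded first derivatives solves the Einstein--massless Vlasov
system. We study what remains of this statement for weak solutions whose
derivatives are bounded in $L^p$ with $p>2$, a bound that still forbids
concentration of energy. For every $p\in(2,3)$ and every spacetime dimension
$d\geq 8$, we determine all the smooth local limits. They are exactly the
metrics with zero scalar curvature and nonnegative Ricci tensor. In
particular, the Vlasov equation fails in this whole range of exponents. The
necessary condition is obtained with microlocal defect measures. The converse
rests on an iteration whose building block is a gravitational wave that is
emitted near one focus and absorbed near another.
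\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A limit of solutions to the Einstein vacuum equations need not be a vacuum
solution. Gravitational waves of small amplitude and high frequency disappear
from the metric in the limit, but their energy remains as an effective matter
field. This effect was computed by Isaacson~\cite{Isaacson} and
Choquet-Bruhat~\cite{CB}. Burnett~\cite{Burnett} conjectured that it always
has the same form:
\begin{center}
\emph{a uniform limit of vacuum metrics with uniformly bounded first
derivatives solves the Einstein--massless Vlasov system.}
\end{center}
The conjecture has an algebraic part: the effective stress tensor is a
superposition of null dusts. In this direction, Green and Wald~\cite{GW} proved
that it is trace free and satisfies the weak energy condition. The conjecture
also has a dynamical part: the dusts follow null geodesics and exchange no
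energy. This is the Vlasov equation.

The dynamical part was proven by Huneau and Luk under a $U(1)$ symmetry in an
elliptic gauge~\cite{HL-U1}; see also Guerra and Teixeira da Costa~\cite{GT}.
Without symmetry, it was proven in generalized wave coordinates under
additional bounds on second derivatives~\cite{HL-wave}. Luk and
Rodnianski~\cite{LR} treated angularly regular spacetimes, where the metrics
are only bounded in $H^1$ in two null directions. The limit is then a pair of
null dusts, even if energy concentrates. We refer to~\cite{LL} for
torus-symmetric spacetimes with square-integrable connection, to~\cite{MRS} for
energy conditions under uniform convergence, to~\cite{HL-back,Touati-rev} for
the converse problem of reaching a given Vlasov solution, and to the
survey~\cite{HL-survey}.

These results raise the question of the role of the Lipschitz bound. The vacuum
equations make sense for continuous $H^1$-metrics. A bound in $W^{1,p}$ with
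$p>2$ makes the energy densities equi-integrable, and it suffices for the
algebraic part of the conjecture (Proposition~\ref{prop: necessary}). One may
ask whether it also implies the Vlasov equation or, failing that, any other
constraint on the limit.

\medskip
We prove that it does not, for $2<p<3$ and in dimension $d\geq 8$:
\begin{center}
\emph{every smooth metric that satisfies the algebraic part of the conjecture
is locally a uniform limit of weak vacuum solutions bounded in $W^{1,p}$.}
\end{center}
The proof is an iteration that converts matter into gravitational waves. It
relies on two observations.
\begin{itemize}
\item Creating or removing a wave over a short distance requires a large
source, which has to be dominated by the matter already present. The mass of
matter needed becomes small if this is done near a focus. An astigmatic beam
has two foci, so it can be both emitted and absorbed in this way. With foci of
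multiplicity two, the wave and the matter obey the right estimates for all
$p<3$.
\item In a suitable direction in the space of metrics, the Lorentzian scalar
curvature is an elliptic operator with a maximum principle. This allows one to
keep the scalar curvature exactly zero along the iteration.
\end{itemize}

\subsection{Metrics, curvature and weak solutions}

Let $\Omega\subset\R^d$, $d\geq3$, be a bounded connected open set with smooth
boundary. Metrics have signature $(-,+,\dots,+)$. We denote by $\Ric(g)$,
$R(g)$, $\nabla$ and $\Box$ the Ricci tensor, the scalar curvature, the
connection and the wave operator of $g$. For a function $f$, $\nabla f$ is its
gradient.

For a symmetric $2$-tensor $T$, one writes $T\geq0$ if $T(X,X)\geq 0$ for
\emph{all} vectors $X$, and $T>0$ if $T$ is positive definite. The Euclidean
trace and norm are denoted by $\Tr T$ and $|T|$. The contractions with $g$ are
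denoted by $\tr_gT$ and $|T|_g^2$. Trace free means $\tr_g T=0$. For a covector
$\xi$, one sets $\xi^2=\xi\otimes\xi$ and $\p_g(x,\xi)=g_x^{-1}(\xi,\xi)$.

If $g$ is a continuous metric of class $H^1$, its Christoffel symbols are in
$L^2$ and
\[
\Ric(g)_{ab}=\d_c\Gamma^c_{ab}-\d_a\Gamma^c_{cb}
+\Gamma^c_{ce}\Gamma^e_{ab}-\Gamma^c_{ae}\Gamma^e_{cb}
\]
is a distribution~\cite{GeT}. One calls $g$ a \emph{weak vacuum metric} if this
distribution vanishes.

\begin{definition}
A smooth metric $g$ on $\ovl\Omega$ is a $W^{1,p}$-limit of vacuum metrics on
$\Omega$ if there is a sequence of weak vacuum metrics that is bounded in
$W^{1,p}(\Omega)$ and converges uniformly to $g$.
\end{definition}

\subsection{The Vlasov equation and subsolutions}

We allow the Vlasov field to be a measure, as in~\cite{HL-U1,HL-wave}.

\begin{definition}
A smooth metric $g$ solves the Einstein--massless Vlasov system in $\Omega$ if
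there is a nonnegative Radon measure $\mu$ on $\Omega\times\mathbb S^{d-1}$,
supported in $\{\p_g=0\}$, such that
\begin{equation}\label{eq: EV1}
\int_\Omega \chi\Ric(g)\,d\mathrm{vol}_g=\int\chi(x)\,\xi^2\,d\mu,
\qquad \chi\in\Con_c^\infty(\Omega),
\end{equation}
and
\begin{equation}\label{eq: EV2}
\int\{\p_g,a\}\,d\mu=0
\end{equation}
for every smooth function $a$ on $\Omega\times(\R^d\setminus0)$ that is
compactly supported in $x$ and positively homogeneous of degree one in $\xi$.
\end{definition}

\begin{definition}
A subsolution is a smooth metric $g$ on $\ovl\Omega$ such that $R(g)=0$ and
$\Ric(g)>0$ on $\ovl\Omega$.
\end{definition}

An example is the radiation-filled Friedmann metric
$t^{4/(d-2)}(-dt^2+|dx|^2)$, if $\ovl\Omega\subset\{t>0\}$.

\subsection{Main results and open questions}

\begin{theorem}[Approximation]\label{thm: approx}
Let $d\geq8$ and $2<p<3$. Let $g$ be a subsolution. For every $\delta>0$ there
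is a weak vacuum metric $\tilde g\in\Con^0(\ovl\Omega)\cap W^{1,p}(\Omega)$
such that
\[
\|\tilde g-g\|_{L^\infty}\leq\delta
\quad\text{and}\quad
\|\d(\tilde g-g)\|_{L^p}\leq C\,\|\Ric(g)\|_{L^{p/2}}^{1/2}.
\]
The constant $C$ depends only on $d$, $p$ and an upper bound for
$|g|+|g^{-1}|$.
\end{theorem}

This leads to a description of all the smooth local limits.

\begin{theorem}[Characterization of the limits]\label{thm: char}
Let $d\geq8$ and $2<p<3$. For a smooth metric $g$ on $\Omega$ the following
properties are equivalent.
\begin{enumerate}
\item Every point of $\Omega$ is the center of a ball on which $g$ is a
$W^{1,p}$-limit of vacuum metrics.
\item One has $R(g)=0$ and $\Ric(g)\geq0$.
\end{enumerate}
\end{theorem}

The second property does not imply the Vlasov equation.

\begin{theorem}[Failure of the Vlasov equation]\label{thm: fail}
Let $d\geq8$ and $2<p<3$. There are smooth metrics on $\ovl\Omega$ that are
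$W^{1,p}$-limits of vacuum metrics on $\Omega$ and do not solve the
Einstein--massless Vlasov system. Such metrics are $\Con^1$-dense in the set of
subsolutions.
\end{theorem}

The vacuum metrics we construct are weak solutions, and their derivatives are
not uniformly bounded. Theorem~\ref{thm: fail} thus does not contradict the
conjecture in its original Lipschitz form.

Three questions are not answered here. The first is whether the approximating
metrics can be chosen smooth. The second concerns the dimensions $4\leq d\leq7$.
Our beam uses two dimensions for propagation, two for each focus and two for
polarization, which is why we need $d\geq 8$. The third is the range $p\geq3$.
We expect the exponent $3$ to be sharp, because the terms that exchange energy
between waves are cubic in $\d g$. This is only a heuristic and it is not used
below.

\subsection{Method of proof and outline}

The general scheme is that of Nash~\cite{Nash}, as developed for the Euler
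equations by De Lellis and Sz\'ekelyhidi~\cite{DLS}. Our periodic concentrated
perturbations are related to the Mikado flows of~\cite{DS} and to the
intermittent constructions of~\cite{BV,MS}. A flexibility result for the
Riemannian scalar curvature under Burnett's bounds can be found in~\cite{Wan}.

One step of the iteration removes a fixed fraction of the Ricci tensor of a
subsolution. In each of many small boxes, one proceeds as follows.
\begin{itemize}
\item First, one gathers matter in two thin layers at opposite sides of the
box.
\item Second, one builds a periodic array of narrow beams, each with one focus
in each layer.
\item Third, one concentrates the matter of the layers near the foci, and one
concentrates a null dust along the beams.
\item Fourth, one replaces this null dust by a gravitational wave.
\end{itemize}

Section~\ref{sec: geometry} collects the geometric facts we need.
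Section~\ref{sec: osc} describes two ways of perturbing a subsolution. In
Section~\ref{sec: reduction} we state the reduction step and deduce
Theorem~\ref{thm: approx}. The reduction step is proven in
Sections~\ref{sec: I} and~\ref{sec: II}. Theorems~\ref{thm: char}
and~\ref{thm: fail} are proven in Section~\ref{sec: measures}.

\section{Geometry}\label{sec: geometry}

\subsection{Variations of the curvature}

Let $g$ be smooth and $g'=g+h$. The two connections differ by the tensor
$\mathsf C^c_{ab}=\frac12 g'^{ce}(\nabla_ah_{be}+\nabla_bh_{ae}-\nabla_eh_{ab})$,
and
\begin{equation}\label{eq: difference}
\Ric(g')_{ab}=\Ric(g)_{ab}+\nabla_c\mathsf C^c_{ab}-\nabla_a\mathsf C^c_{cb}
+\mathsf C^c_{ce}\mathsf C^e_{ab}-\mathsf C^c_{ae}\mathsf C^e_{cb}.
\end{equation}
The linearized operators are
\begin{align}
D\Ric_g(h)_{ab}&=-\tfrac12\Box h_{ab}
+\tfrac12(\nabla_a\omega_b+\nabla_b\omega_a)+(\text{terms of order }0),
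\label{eq: DRic}\\
DR_g(h)&=\nabla^a\nabla^bh_{ab}-\Box\tr_gh-\Ric(g)^{ab}h_{ab},
\label{eq: DR}
\end{align}
where $\omega_b=\nabla^ah_{ab}-\frac12\nabla_b\tr_gh$. We also recall that a
plane wave
\[
2\,d\varphi\,\big(dv+b_0(\varphi)d\varphi+b_A(\varphi)dy^A\big)
+\sigma_{AB}(\varphi)dy^Ady^B
\]
has Ricci tensor
\begin{equation}\label{eq: plane wave}
-\Big(\tfrac12(\log\det\sigma)''
+\tfrac14\Tr\big((\sigma^{-1}\sigma')^2\big)\Big)d\varphi^2.
\end{equation}

\subsection{Decomposition into null dusts}

The next lemma is classical; see for instance~\cite{SZ}.

\begin{lemma}\label{lem: null}
Let $T\geq0$ be trace free at a point. Then $T=\sum_{i=1}^d\xi_i^2$ with null
covectors $\xi_i$. In particular, there is a null covector $\xi$ with
$\xi^2\leq T$ and $|\xi|^2\geq\Tr T/d$.
\end{lemma}

\begin{proof}
The matrix $T^{1/2}g^{-1}T^{1/2}$ has zero Euclidean trace. Its quadratic form
thus vanishes at some unit vector and, by induction, on an orthonormal basis
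$(o_i)$. One sets $\xi_i=T^{1/2}o_i$.
\end{proof}

\subsection{An elliptic direction for the scalar curvature}

As in the Riemannian case~\cite{FM}, we use that $DR_g$ is underdetermined
elliptic. Let $\mathsf e$ be the tensor with contravariant components
$\mathsf e^{ab}=\delta^{ab}$, indices being lowered with $g$. For a function
$v$ set
\[
k_g(v)=|\det g|^{-1/2}\,v\,
\Big(\mathsf e-\frac{\tr_g\mathsf e}{d-1}\,g\Big).
\]
Then $k_g(v)-(\tr_gk_g(v))g=|\det g|^{-1/2}v\,\mathsf e$. With~\eqref{eq: DR}
one finds
\begin{equation}\label{eq: L}
\LL_gv:=|\det g|^{1/2}DR_g(k_g(v))=\Delta v+\dv(\mathsf bv)-\mathsf cv.
\end{equation}
Here $\Delta$ and $\dv$ are Euclidean, and
\[
\mathsf b^c=\sum_a\Gamma^c_{aa},\qquad
\mathsf c=\Tr\Ric(g)-\frac{\tr_g\mathsf e}{d-1}R(g).
\]

\begin{lemma}\label{lem: invert}
Let $d<p_0<\infty$. Suppose $|\mathsf b|\leq M$ and $0\leq\mathsf c\leq M$. The
operator $\LL v=\Delta v+\dv(\mathsf bv)-\mathsf cv$ is an isomorphism from
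$W_0^{1,p_0}(\Omega)$ onto $W^{-1,p_0}(\Omega)$. The norm of its inverse is
bounded in terms of $\Omega$, $p_0$ and $M$.
\end{lemma}

\begin{proof}
The operator is a compact perturbation of $\Delta$ and has index zero. An
element of the kernel of its adjoint $\Delta-\mathsf b\cdot\d-\mathsf c$ lies in
$W^{2,p_0}$ by elliptic regularity. It vanishes by the maximum principle
\cite[Chapter 9]{GiTr}. Hence $\LL$ is invertible.

If the bound fails, there are such operators $\LL_n$ and unit vectors $v_n$
with $\LL_nv_n\to0$. Along a subsequence, the coefficients converge weakly-$*$
and $v_n$ converges uniformly. The limit of $v_n$ is in the kernel of the limit
operator, so it vanishes. Then $\Delta v_n\to0$ in $W^{-1,p_0}$, a
contradiction.
\end{proof}

\section{Oscillating perturbations of a subsolution}\label{sec: osc}

In this section $g$ is a subsolution, $U\subset\Omega$ is open, and
$\Phi:U\to\R^m$ is a smooth submersion. Set $\T=\R/2\pi\mathbb Z$. For a
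profile $f(x,\theta)$ on $U\times\T^m$ one writes
\[
[f](x)=f\big(x,\Phi(x)/\eps\big),
\]
and $\bar f(x)$ for the mean of $f$ in $\theta$. The notation $\d_A$ stands for
$\d/\d\theta^A$. Remainders are uniform on $\ovl\Omega$ as $\eps\to0$.

\subsection{Restoring the scalar curvature}

Let $k_1,k_2\in\Con_c^\infty(U\times\T^m)$ be symmetric tensors, with $k_1$ odd
and $k_2$ even in $\theta$. Set
\[
\hat g=g+\eps[k_1]+\eps^2[k_2].
\]
A derivative acts on profiles as $\d_x+\eps^{-1}d\Phi^A\d_A$. Hence
$\Ric(\hat g)=[\mathcal R]$, where $\eps\mathcal R$ is smooth in
$(x,\theta,\eps)$. Away from the supports of $k_1$ and $k_2$ one has
$\mathcal R=\Ric(g)$.

\begin{proposition}\label{prop: correct}
Suppose that $\mathcal R=T(x,\theta)+O(\eps)$, with $T>0$ and $\tr_gT=0$. For
$\eps$ small there is a subsolution $g_\eps$ such that
\[
\|g_\eps-\hat g\|_{\Con^1}=o(\eps),\qquad
\|g_\eps-\hat g\|_{\Con^2}=o(1),\qquad
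\Ric(g_\eps)=[T]+o(1).
\]
\end{proposition}

\begin{proof}
Set $\alpha=1/4$. One has $|\d^j\hat g|\lesssim\eps^{1-j}$ for $j\geq1$. By
assumption, $R(\hat g)=[\eps R_1+\eps^2R_2]$ with $R_1(x,\theta)$ and
$R_2(x,\theta,\eps)$ smooth and compactly supported in $x$. The profile of
$\hat g$ and the action of derivatives are invariant under
$(\theta,\eps)\mapsto(-\theta,-\eps)$. Thus $R_1$ is odd in $\theta$, and
$R_1=\d_AS^A$ for some smooth profiles $S^A$ with compact support. If the
vector fields $Z_A$ satisfy $Z_A\Phi^B=\delta_A^B$, then
$\eps[R_1]=\dv(\eps^2[S^A]Z_A)+O(\eps^2)$. Consequently,
$N_0=|\det\hat g|^{1/2}R(\hat g)$ satisfies
\[
N_0=\dv F_0+f_0,\qquad
\|F_0\|_{\Con^\alpha}+\|f_0\|_{L^\infty}\lesssim\eps^{2-\alpha},\qquad
\|N_0\|_{\Con^\alpha}\lesssim\eps^{1-\alpha}.
\]

We seek $g_\eps=\hat g+k_{\hat g}(v)$ with $v=0$ on $\d\Omega$. The scalar
curvature is the divergence of a first-order expression plus a first-order
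expression. The equation $R(g_\eps)=0$ thus reads
\begin{equation}\label{eq: fixed point}
\LL_{\hat g}v=-N_0+\dv F(v)+f(v).
\end{equation}
Here $F(v)$ and $f(v)$ are smooth functions of $(\hat g,\d\hat g,v,\d v)$ that
vanish to second order at $(v,\d v)=0$.

The coefficients $\mathsf b$ and $\mathsf c$ of $\LL_{\hat g}$ are uniformly
bounded, and $\mathsf c>0$ for $\eps$ small. Suppose $\LL_{\hat g}v=\dv F+f$
with $v=0$ on $\d\Omega$. Lemma~\ref{lem: invert} with $p_0$ large gives
$\|v\|_{\Con^\alpha}\lesssim\|F\|_{L^\infty}+\|f\|_{L^\infty}$. Since
$\|\mathsf b\|_{\Con^\alpha}\lesssim\eps^{-\alpha}$, the Schauder estimate for
$\Delta$ then gives
\[
\|v\|_{\Con^{1,\alpha}}\lesssim
\eps^{-\alpha}\big(\|F\|_{\Con^\alpha}+\|f\|_{L^\infty}\big).
\]
Hence $\|\LL_{\hat g}^{-1}N_0\|_{\Con^{1,\alpha}}\lesssim\eps^{3/2}$. On a ball
of radius $O(\eps^{3/2})$ in $\Con^{1,\alpha}$, the map
$v\mapsto\LL_{\hat g}^{-1}(\dv F(v)+f(v))$ has Lipschitz constant
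$O(\eps^{3/2-2\alpha})$. The contraction principle yields a solution
to~\eqref{eq: fixed point} with $\|v\|_{\Con^{1,\alpha}}\lesssim\eps^{3/2}$.

The equation is quasilinear and elliptic, so $v$ is smooth on $\ovl\Omega$. In
nondivergence form it reads $\mathsf a^{ab}\d_a\d_bv=-N_0+N_1$. One has
$\mathsf a=\Id+o(1)$ in $\Con^\alpha$. Each term of $N_1$ contains a factor $v$
or $\d v$, at most one factor $\d^2\hat g$, and no second derivative of $v$.
Therefore
\[
\|v\|_{\Con^{2,\alpha}}\lesssim
\eps^{1-\alpha}+\eps^{-1-\alpha}\eps^{3/2}\lesssim\eps^{1/4}.
\]
The tensor $k=k_{\hat g}(v)$ is thus $O(\eps^{3/2})$ in $\Con^1$ and
$O(\eps^{1/4})$ in $\Con^2$. Finally,
$|\Ric(g_\eps)-\Ric(\hat g)|\lesssim|\d^2k|+|\d k|+\eps^{-1}|k|=o(1)$.
\end{proof}

\subsection{Noncharacteristic oscillations}

The first perturbation rearranges matter and is small in $\Con^1$.

\begin{corollary}\label{cor: matter}
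Suppose that the matrix $\gamma^{AB}=g^{-1}(d\Phi^A,d\Phi^B)$ is positive
definite or negative definite. Let $S\in\Con_c^\infty(U\times\T^m)$ be a
symmetric tensor, even in $\theta$, such that
\[
\bar S=0,\qquad\tr_gS=0,\qquad S(\nabla\Phi^A,\cdot)=0,\qquad\Ric(g)+S>0.
\]
Define $K$ by $-\frac12\gamma^{AB}\d_A\d_BK=S$ and $\bar K=0$. Then
Proposition~\ref{prop: correct} applies to $\hat g=g+\eps^2[K]$, with
$T=\Ric(g)+S$.
\end{corollary}

\begin{proof}
The tensor $K$ is even and trace free, and $K(\nabla\Phi^A,\cdot)=0$. For
$h=\eps^2[K]$, the profile of $\omega$ in~\eqref{eq: DRic} is thus $O(\eps^2)$.
Hence $D\Ric_g(h)$ has profile $S+O(\eps)$. The nonlinear terms are
$O(\eps^2)$.
\end{proof}

\subsection{Characteristic oscillations}

The second perturbation is a gravitational wave. The computation is that of
Choquet-Bruhat~\cite{CB} and Touati~\cite{Touati-go}, except that no transport
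equation is imposed on the amplitude.

\begin{corollary}\label{cor: wave}
Suppose that $m=1$ and that $\Phi=\varphi$ satisfies
$g^{-1}(d\varphi,d\varphi)=0$. Set $L=\nabla\varphi$. Let
$H\in\Con_c^\infty(U)$ be symmetric and trace free, with $H(L,\cdot)=0$.
Suppose that
\[
T=\Ric(g)-\tfrac18|H|_g^2\,d\varphi^2
-\big(\nabla_LH+\tfrac12(\Box\varphi)H\big)\cos\theta>0
\]
for all $\theta$. Then there are subsolutions $g_\eps$ such that
\[
g_\eps=g+O(\eps),\qquad
|\d(g_\eps-g)|\leq|d\varphi|\,|H|+o(1),\qquad
\Ric(g_\eps)=[T]+o(1).
\]
\end{corollary}

\begin{proof}
For a symmetric tensor $K$ set
$\mathcal DK=K(L,\cdot)-\frac12(\tr_gK)d\varphi$. This map is onto the
covectors, since $L\neq0$ and $K\mapsto K-\frac12(\tr_gK)g$ is invertible.
Choose $K_1,K_2\in\Con_c^\infty(U)$ with $(\mathcal DK_1)_b=\nabla^aH_{ab}$ and
$\mathcal DK_2=\frac3{32}|H|_g^2d\varphi$. Set
\[
k_1=H\sin\theta,\qquad k_2=K_1\cos\theta+K_2\cos2\theta.
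\]
For $h=\hat g-g$, the profile of $\omega$ in~\eqref{eq: DRic} is
$-\frac3{16}\eps|H|_g^2\sin2\theta\,d\varphi+O(\eps^2)$. As $L$ is null, the
profile of $D\Ric_g(h)$ is
\[
-\big(\nabla_LH+\tfrac12(\Box\varphi)H\big)\cos\theta
-\tfrac38|H|_g^2\cos2\theta\,d\varphi^2+O(\eps).
\]
The nonlinear terms are $O(\eps)$, except for those that are quadratic in $k_1$
and in which both derivatives fall on the phase. These can be computed with
$g$, $d\varphi$ and $H$ frozen at a point. The metric is then a plane wave,
and~\eqref{eq: plane wave} gives the value
\[
\big(\tfrac12\cos2\theta-\tfrac14\cos^2\theta\big)|H|_g^2\,d\varphi^2
=\big(\tfrac38\cos2\theta-\tfrac18\big)|H|_g^2\,d\varphi^2.
\]
Thus $\mathcal R=T+O(\eps)$. The tensor $T$ is trace free, and
Proposition~\ref{prop: correct} applies.
\end{proof}

\section{The reduction step and proof of the approximation theorem}
\label{sec: reduction}

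Until the end of Section~\ref{sec: II} we assume $d\geq8$ and $2<p<3$. We set
$q=p/2<3/2$. For a subsolution $g$ set
\[
\mathcal E(g)=\int_\Omega\big(\Tr\Ric(g)\big)^q\,dx.
\]
Since $\Ric(g)>0$, this quantity is comparable to $\|\Ric(g)\|_{L^q}^q$.

\begin{proposition}[Reduction step]\label{prop: reduction}
Let $\Lambda>0$. There are $c\in(0,1)$ and $C>0$, depending only on $d$, $p$
and $\Lambda$, with the following property. If $g$ is a subsolution with
$|g|+|g^{-1}|\leq\Lambda$ and if $\delta>0$, there is a subsolution $g'$ such
that
\[
\|g'-g\|_{L^\infty}\leq\delta,\qquad
\|\d(g'-g)\|_{L^p}^p\leq C\,\mathcal E(g),\qquad
\mathcal E(g')\leq(1-c)\,\mathcal E(g).
\]
\end{proposition}

A proof is given in Sections~\ref{sec: I} and~\ref{sec: II}.

\begin{proof}[\bfseries Proof of Theorem~\ref{thm: approx}]
Take $\Lambda$ with $|g|+|g^{-1}|\leq\Lambda/2$. One may assume that every
symmetric tensor within distance $\delta$ of $g$ is Lorentzian and satisfies
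the bound with $\Lambda$. Set $g^{(0)}=g$. Let $g^{(j+1)}$ be obtained from
$g^{(j)}$ by Proposition~\ref{prop: reduction}, with $2^{-j-1}\delta$ in place
of $\delta$. Then
\[
\mathcal E(g^{(j)})\leq(1-c)^j\mathcal E(g),\qquad
\|\d(g^{(j+1)}-g^{(j)})\|_{L^p}^p\leq C(1-c)^j\mathcal E(g).
\]
The sequence converges in $\Con^0\cap W^{1,p}$ to a metric $\tilde g$ that
satisfies the two required estimates. The Christoffel symbols converge in
$L^2$, so $\Ric(g^{(j)})\to\Ric(\tilde g)$ as distributions. Since
$\Ric(g^{(j)})\to0$ in $L^q$, one has $\Ric(\tilde g)=0$.
\end{proof}

\section{Proof of the reduction step I: a beam with two foci}\label{sec: I}

\subsection{Localization and parameters}

Fix $x_0\in\Omega$ and set $\tau_0=\Tr\Ric(g)(x_0)$. Let $\xi$ be given by
Lemma~\ref{lem: null} for $T=\Ric(g)(x_0)$. Choose normal coordinates
$(t,z,y^1,\dots,y^{d-2})$ centered at $x_0$ such that
\[
g(x_0)=-dt^2+dz^2+|dy|^2,\qquad\xi=\nu(dz-dt),\quad\nu>0.
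\]
One can do so with the differential of the coordinate change at $x_0$, and its
inverse, bounded in terms of $d$ and $\Lambda$. Then
$c\tau_0\leq\nu^2\leq C\tau_0$. For some $m_0>0$ one has
\begin{equation}\label{eq: margin}
\Ric(g)(x_0)-\tfrac14\xi^2\geq m_0\Id.
\end{equation}
We work in the box $Q=\{|t|,|z|,|y|<10r\}$ and keep the notation $\Tr$ for the
trace in the original coordinates. Constants $c$ and $C$ depend only on $d$,
$p$ and $\Lambda$. Constants in $O(r^j)$ may depend on $g$ and $x_0$, but not
on the parameters
\[
r,\quad\kappa,\quad\eps_1,\quad\ell,\quad\eps_2,\quad\eps_3.
\]
These parameters are chosen small in this order.

We shall construct subsolutions $g_1$, $g_2$ and $g_3$, with oscillations at
the scales $\eps_1$, $\eps_2$ and $\eps_3$ supported in $Q$. The metric $g_3$
will be arbitrarily close to $g$ in $\Con^0(\ovl\Omega)$ and in
$\Con^2(\ovl\Omega\setminus Q)$. For $r\leq r_0(g,x_0)$ it will satisfy
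\begin{equation}\label{eq: local goal}
\int_Q|\d(g_3-g)|^p\leq C\tau_0^q|Q|,\qquad
\int_Q\big(\Tr\Ric(g_3)\big)^q\leq(1-c)\,\tau_0^q|Q|.
\end{equation}

This implies Proposition~\ref{prop: reduction}. Indeed,
$\Tr\Ric(g)=\tau_0+O(r)$ near $Q$, and $Q$ fills a fixed fraction of a ball
centered at $x_0$. By the Vitali covering theorem, one finds finitely many such
boxes, with disjoint closures, that carry a fixed fraction of $\mathcal E(g)$.
The open set $U$ of Section~\ref{sec: osc} need not be connected. Each of the
three perturbations is therefore performed in all the boxes at once, with a
common value of $\eps_j$. Summing~\eqref{eq: local goal} gives the result. We
describe the construction in one box.

\subsection{Two layers of matter}

Set $P=C_*\nu/r$, where $C_*$ is a numerical constant fixed in
Section~\ref{sec: cell}. Project $dt$, $dy^5$ and $dy^6$ on the $g$-orthogonal
complement of $dz$ and normalize them. Call the results $f_0$, $f_5$ and $f_6$,
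and set
\[
B_0=2f_0^2+f_5^2+f_6^2.
\]
This tensor is nonnegative and trace free, and $B_0(\nabla z,\cdot)=0$.

Let $\kappa<r/4$ satisfy $P\kappa\leq r$. Define the layers
\[
\Sigma=Q\cap\big\{\,\big||z|-r\big|<\kappa\big\}.
\]
Take $\chi\in\Con_c^\infty(\Sigma;[0,1])$ equal to $1$ near
$\{|z|=r,\ |t|,|y|\leq8r\}$. Take a smooth even function
$\beta_0:\T\to[-r,P]$ with mean zero, equal to $P$ near $0$. Apply
Corollary~\ref{cor: matter} with $\Phi=|z|-r$ and $S=\chi\beta_0B_0$.

For $\eps_1$ small one obtains a subsolution $g_1$, arbitrarily close to $g$ in
$\Con^1$, and also in $\Con^2$ outside $\Sigma$. In $Q$ one has
\begin{equation}\label{eq: g1}
\begin{gathered}
g_1=g(x_0)+O(r^2),\qquad\d g_1=O(r),\qquad
|\d^2g_1|\leq O(1)+CP\,\mathbf 1_\Sigma,\\
\Ric(g_1)\geq\Ric(g)-O(r)\Id.
\end{gathered}
\end{equation}
Moreover, there is $\kappa_0\in(0,\kappa)$ such that
\begin{equation}\label{eq: layer}
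\Ric(g_1)\geq\Ric(g)+PB_0-O(r)\Id
\quad\text{if }\big||z|-r\big|\leq\kappa_0\text{ and }|t|,|y|\leq8r.
\end{equation}
From now on $g_1$ is fixed. Unless otherwise stated, $\nabla$, $\Box$ and
orthogonality refer to $g_1$.

\subsection{A null congruence and a polarization}

\begin{lemma}\label{lem: congruence}
There are smooth functions $u$ and $Y=(Y^1,\dots,Y^{d-2})$, equal to $-t$ and
$y$ on $\{z=0\}$, such that $L=\nabla u$ is null and $LY=0$. The functions
$(u,z,Y)$ are coordinates on a region $\U=\{|u|,|Y|<3r,\ |z|<2r\}$ contained in
$\{|t|,|y|<8r\}$. In $\U$ one has
\[
du=dz-dt+O(r),\qquad dY=dy+O(r),\qquad\nabla du=O(r).
\]
\end{lemma}

\begin{proof}
On $\{z=0\}$ the eikonal equation determines $\d_zu=1+O(r^2)$ as a smooth
function of $g_1$. Differentiating it gives $\nabla du=O(r)$ there.
By~\eqref{eq: g1}, the null geodesics with initial velocity $\nabla u$ have
velocity $\d_t+\d_z+O(r^2)$ for $|z|\leq2r$. The norm of the curvature tensor
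has integral $O(r)+CP\kappa=O(r)$ along each of them. By Gronwall's lemma, the
Jacobi fields of this family with unit initial value vary by $O(r^2)$ and have
covariant derivative $O(r)$. The geodesics thus define a map that is
$\Con^1$-close to a linear isomorphism on a convex set, hence a diffeomorphism.
One extends $u$ and $Y$ as constants along the geodesics, and the estimates
follow.
\end{proof}

Since $LY^A=0$, each $dY^A$ is orthogonal to $du$. Differentiating this
relation gives $\nabla_LdY^A=O(r)$. Let $e_1,\dots,e_6$ be obtained from
$dY^1,\dots,dY^6$ by the Gram--Schmidt process. This is where $d\geq8$ is used.
One has $\nabla_Le_i=O(r)$. Let $e_0$ be the normalized projection of $dt$ on
the orthogonal complement of $dY^1,\dots,dY^4$. Set
\[
B=2e_0^2+e_5^2+e_6^2.
\]
Both $B$ and $du^2$ are nonnegative and trace free. Both vanish when contracted
with $\nabla Y^1,\dots,\nabla Y^4$. As $e_i=f_i+O(r)$ for $i=0,5,6$, one has
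\begin{equation}\label{eq: B B0}
B\leq2B_0+O(r^2)\Id.
\end{equation}

For $i=5,6$, let $e_i^\pm$ be parallel along $L$ and equal to $e_i$ on
$\{z=\pm r\}$. Then $e_i^\pm-e_i=O(r)|z\mp r|$. Set
$E^\pm=(e_5^\pm)^2-(e_6^\pm)^2$ and
\[
E=\big(1-\zeta(z/r)\big)E^-+\zeta(z/r)E^+,
\]
where $\zeta$ is smooth, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on
$[\frac12,\infty)$. The tensor $E$ is trace free and $E(L,\cdot)=0$. Since
$E^+-E^-=O(r^2)$, one has
\begin{equation}\label{eq: E}
|E|_{g_1}^2=2+O(r),\qquad\nabla_LE=O(r)\,\mathbf 1_{|z|\leq r/2}.
\end{equation}
Denote by $s=1-|z|/r$ the relative distance to the nearest layer. If
$0\leq s\leq4\ell$, then
\begin{equation}\label{eq: E B}
\pm E\leq2B+\ell^2O(r^4)\Id.
\end{equation}

\subsection{The cell problem}\label{sec: cell}

From now on $\Phi=(Y^1,\dots,Y^4)$, and $\theta$ has four components. Set
$\gamma^{AB}=g_1^{-1}(dY^A,dY^B)$ for $1\leq A,B\leq4$. In the coordinates
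$(u,z,Y)$ one has $L=N\d_z$ with $N=1+O(r)$. Set
$\tilde\gamma=\gamma/N=\Id+O(r)$.

Let $\Pi$ be a fixed orthogonal projection of rank two in $\R^4$. For fixed
$(u,Y)$ set
\[
G=\int_{-r}^r\tilde\gamma\,dz,\qquad
J(z)=-G^{1/2}\Pi G^{1/2}+\int_{-r}^z\tilde\gamma\,dz'.
\]
The matrices $J(-r)\leq0$ and $J(r)=G^{1/2}(\Id-\Pi)G^{1/2}\geq0$ both have
rank two. Denote their ranges by $\mathcal P_-$ and $\mathcal P_+$. These are
the two focal planes.

One has $\frac12\Id\leq\d_zJ\leq2\Id$. For $|z|<r$, the min-max principle shows
that $J(z)$ has two eigenvalues in $[\frac12(r+z),2(r+z)]$ and two in
$[-2(r-z),-\frac12(r-z)]$. Hence, in operator norm,
\begin{equation}\label{eq: J}
\begin{gathered}
\|J\|\leq4r,\qquad\|J^{-1}\|\leq\frac2{rs},\qquad|\det(J/4r)|\geq cs^2,\\
\|J(z)-J(\pm r)\|\leq2rs\quad\text{if }\pm z\geq0.
\end{gathered}
\end{equation}

We now place matter near the focal planes. Let $\ell$ satisfy
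$4\ell r\leq\kappa_0$. For $\pm z>0$ and $\theta\in[-\pi,\pi]^4$ set
\[
\beta(x,\theta)=\frac{C_1\nu}{r\ell^2}\;
\chi_1\Big(\frac ur,\frac Yr\Big)\,\chi_2\Big(\frac s\ell\Big)\,
\chi_3\Big(\frac{\dist(\theta,\mathcal P_\pm)}\ell\Big)\,\chi_4(|\theta|),
\]
and extend $\beta$ periodically. The constant $C_1$ is chosen below. The
$\chi_j$ are fixed smooth cutoffs with values in $[0,1]$ such that
\begin{itemize}
\item $\chi_1(u/r,Y/r)=1$ for $|u|,|Y|\leq2r$, with support in $|u|,|Y|<3r$;
\item $\chi_2=1$ on $[2,3]$, with support in $(1,4)$;
\item $\chi_3=1$ on $[0,3]$, with support in $[0,4)$;
\item $\chi_4=1$ on $[0,2]$, with support in $[0,3)$.
\end{itemize}
The $\theta$-support of $\beta$ has measure at most $C\ell^2$. Thus
$\bar\beta\leq C_2C_1\nu/r$, with $C_2$ a numerical constant.

This matter bends the rays through a potential $V$, defined by
\[
-\tfrac12\gamma^{AB}\d_A\d_Bv_\beta=\beta-\bar\beta,\qquad
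\bar v_\beta=0,\qquad V=\frac{B(L,L)}{2N}\,v_\beta.
\]
The gradient of the Green function on $\T^4$ is bounded by $C|\theta|^{-3}$.
The integral of $|\theta|^{-3}$ over the $4\ell$-neighborhood of any affine
$2$-plane of $\R^4$ is at most $C\ell$. Applying this to $\beta$ and
$\d_\theta\beta$ gives
\begin{equation}\label{eq: V}
|\d_\theta V|\leq\frac{CC_1\nu}{r\ell},\qquad
|\d_\theta^2V|\leq\frac{CC_1\nu}{r\ell^2}.
\end{equation}

\begin{lemma}\label{lem: cell}
There is a numerical constant $C_0$ such that the following holds if
$C_1\nu r$ is small. There are smooth functions $\psi$ and $\rho\geq0$ on
$(\U\cap\{s>\ell\})\times\R^4$, even in $\theta$, that solve
\begin{align}
L\psi+\tfrac12\gamma^{AB}\d_A\psi\,\d_B\psi&=NV,\label{eq: HJ}\\
L\rho+\gamma^{AB}\d_A\psi\,\d_B\rho
+\tfrac12(\gamma^{AB}\d_A\d_B\psi)\rho&=0.\label{eq: transport}
\end{align}
The function $\rho$ is supported in $|\theta|\leq2$ and, as a function on
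$\T^4$, satisfies
\[
\ovl{\rho^2}=1,\qquad\rho\leq C_0/s.
\]
If $s\leq3\ell$ and $\pm z>0$, then $\dist(\theta,\mathcal P_\pm)\leq3\ell$ on
$\supp\rho$.
\end{lemma}

\begin{proof}
The variables $(u,Y)$ are parameters. For $s\geq4\ell$ one has $V=0$, and we
set
\[
\psi=\tfrac12\,\theta\cdot J^{-1}\theta,\qquad
\rho=|\det(J/4r)|^{-1/2}\rho_0(4rJ^{-1}\theta).
\]
Here $\rho_0\geq0$ is a fixed smooth even function, supported in the unit ball,
with $\int\rho_0^2=(2\pi)^4$. Both equations hold because
$\d_zJ=\tilde\gamma$. The rays that carry $\rho$ are $\theta=J(z)\sigma/4r$
with $|\sigma|\leq1$. If they are continued with $V=0$, then by~\eqref{eq: J}
they satisfy $|\theta|\leq1$ and $\dist(\theta,\mathcal P_\pm)\leq s/2$.

For $\ell<s\leq4\ell$ we use the characteristic system
\[
\d_z\theta=\tilde\gamma\eta,\qquad\d_z\eta=\d_\theta V,
\]
with $\eta=J^{-1}\theta$ at the value $z_0$ where $s=4\ell$. In the variables
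$z/(\ell r)$ and $\ell r\eta$, the interval has length $3$ and the initial
momentum is a linear function of $\theta$ with norm at most $1/2$. The force
becomes $(\ell r)^2\d_\theta V$. By~\eqref{eq: V}, it is bounded by
$CC_1\nu r\ell$ and its Lipschitz constant is at most $CC_1\nu r$.

Without the force, the map $\theta(z_0)\mapsto\theta(z)$ is $J(z)J(z_0)^{-1}$.
This matrix and its inverse are bounded by a numerical constant, since
$\|J(z)-J(z_0)\|\leq6\ell r$ and $\|J^{-1}\|\leq2/(\ell r)$. The force changes
the map by at most $CC_1\nu r\ell$, and its differential by at most
$CC_1\nu r$. For $C_1\nu r$ small, the map is thus a diffeomorphism of $\R^4$
with a numerical bi-Lipschitz constant.

The method of characteristics then extends $\psi$.
Equation~\eqref{eq: transport} means that the measure $\rho^2d\theta$ is
transported by these diffeomorphisms. This gives all the properties of $\rho$.
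Both functions are even because $V$ is even.
\end{proof}

We now set $C_1=8C_0$ and $C_*=2C_1C_2$, so that
\begin{equation}\label{eq: beta mean}
\bar\beta\leq P/2.
\end{equation}

\subsection{The slow amplitude}

Let $a_0$ solve $La_0+\frac12(\Box u)a_0=0$. Its data on $\{z=0\}$ is chosen
smooth, with values in $[0,\nu]$, equal to $\nu$ for $|u|,|Y|\leq r$, and
supported in $|u|,|Y|<2r$. Along each ray, $a_0$ is constant up to a factor
$1+O(r^2)$. Take a smooth nondecreasing $\chi_5$, equal to $0$ on $(-\infty,2]$
and to $1$ on $[3,\infty)$, with $\chi_5'\leq2$. Set
\[
a=a_0\,\chi_5(s/\ell),\qquad\dot a=La+\tfrac12(\Box u)a.
\]
The function $\dot a$ is supported in $2\ell\leq s\leq3\ell$, and
$|\dot a|\leq8\nu/(r\ell)$. By Lemma~\ref{lem: cell}, all four cutoffs in
$\beta$ equal $1$ on the support of $\dot a\rho$. Hence
\begin{equation}\label{eq: domination}
2|\dot a|\rho\leq\beta\leq\frac{C_1\nu}{r\ell^2}.
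\end{equation}

\section{Proof of the reduction step II: emission and absorption}
\label{sec: II}

In this section $\eps=\eps_2$, and $[f]=f(x,\Phi/\eps)$ with
$\Phi=(Y^1,\dots,Y^4)$. The notation $o(\cdot)$ and $\lesssim$ refer to
$\eps\to0$, with $r$, $\kappa$, $\eps_1$ and $\ell$ fixed.

\subsection{Concentration of the matter}

Set $I=\frac18a^2|E|_{g_1}^2$ and
\[
T_1=\Ric(g_1)-I\,du^2-\bar\beta B.
\]
One has $0\leq I\leq\nu^2/4+O(r)$ and $\nu^2du^2=\xi^2+O(r)$. On the support of
$\bar\beta$, \eqref{eq: B B0} and~\eqref{eq: beta mean} give
$\bar\beta B\leq PB_0+O(r)\Id$, and~\eqref{eq: layer} applies.
With~\eqref{eq: margin} and~\eqref{eq: g1} one obtains
\begin{equation}\label{eq: T1}
T_1\geq\big(m_0-O(r)\big)\Id\quad\text{in }Q.
\end{equation}

Consider
\[
S=I(\rho^2-1)\,du^2+(\beta-\bar\beta)B.
\]
One has $\Ric(g_1)+S\geq T_1>0$ in $Q$. The other assumptions of
Corollary~\ref{cor: matter} hold by construction. One obtains a subsolution
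$g_2$, with $g_2\to g_1$ in $\Con^1$ as $\eps\to0$, such that
\begin{equation}\label{eq: Ric g2}
\Ric(g_2)=T_1+I[\rho^2]\,du^2+[\beta]B+o(1).
\end{equation}
Since $du(L)=0$, the profile $K$ of that corollary satisfies $K(L,L)=2NV$.

\subsection{An exact phase}

\begin{lemma}\label{lem: phase}
For $\eps$ small, there is a smooth solution $\varphi$ to
$g_2^{-1}(d\varphi,d\varphi)=0$ in a neighborhood of $\supp[a\rho]$. On this
support it satisfies
\[
d\varphi=du+\eps[\d_A\psi]dY^A+o(\eps),\qquad
\Box_{g_2}\varphi=\Box u+[\gamma^{AB}\d_A\d_B\psi]+o(1).
\]
\end{lemma}

\begin{proof}
Consider the points of $\U\cap\{s>\ell\}$ where $\Phi/\eps$ has a
representative $\theta$ with $|\theta|<3$. There, set
$\hat\varphi=u+\eps^2\psi(x,\theta)$. All estimates below are made for
$(x,\theta)$ in a fixed compact subset of this region.

Let $\hat g=g_1+\eps^2[K]$. As $du$ is null and orthogonal to the $dY^A$, the
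profile of $w=\hat g^{-1}(d\hat\varphi,d\hat\varphi)$ is
\[
\eps^2\big(2L\psi+\gamma^{AB}\d_A\psi\,\d_B\psi-K(L,L)\big)
+\eps^3w_1(x,\theta,\eps),
\]
with $w_1$ smooth. The first term vanishes by~\eqref{eq: HJ}.

The graph of $d\hat\varphi$ is invariant under the Hamiltonian flow of
$\hat\p=\p_{\hat g}-w$. For bounded covectors, the second derivatives of
$\hat\p$ are bounded and its third derivatives are $\lesssim\eps^{-1}$. The
same holds for $\hat\varphi$. By Proposition~\ref{prop: correct},
$\p_{g_2}-\hat\p$ is $o(\eps)$ in $\Con^1$ and $o(1)$ in $\Con^2$.

In the variables $(x,\theta)$, the characteristics of $\hat\varphi$ converge to
the integral curves of $L+\gamma^{AB}\d_A\psi\,\d_B$. These curves preserve the
support of $a_0\rho$. Consider the characteristics that start from a small
fixed neighborhood of this support in $\{z=0\}$, and follow them until
$s=3\ell/2$. They stay in a compact subset of the region above. They cover a
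$c'\eps$-neighborhood of $\supp[a\rho]$, with $c'>0$ independent of $\eps$.

From the same initial points, solve the characteristic system of $\p_{g_2}$
with the data $\varphi=\hat\varphi$ on $\{z=0\}$. The initial covectors of the
two systems differ by $o(\eps)$, and their derivatives by $o(1)$. By Gronwall's
lemma, the trajectories differ by $o(\eps)$. The coefficients of the two
linearized systems then differ by $o(1)+\eps^{-1}o(\eps)$, and so do their
solutions.

Thus the map from the first family of curves to the second moves points by
$o(\eps)$ and has differential $\Id+o(1)$. It is therefore injective on the
$c'\eps/2$-neighborhood of $\supp[a\rho]$, and the image of that set contains a
neighborhood of $\supp[a\rho]$. The method of characteristics gives a solution
$\varphi$ there. One has $d\varphi=d\hat\varphi+o(\eps)$ and
$\d^2\varphi=\d^2\hat\varphi+o(1)$, which implies the result.
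\end{proof}

\subsection{The wave}

Denote by $\nabla'$ the connection of $g_2$ and set $L'=\nabla'\varphi$. We
first adapt $E$ to $(g_2,\varphi)$. For a covector $\alpha$ set
$\varpi\alpha=\alpha-\frac{\alpha(L')}{dz(L')}dz$. Apply $\varpi$ to both
indices of $E$, and subtract the multiple of $(\varpi e_5)^2$ that makes the
result trace free for $g_2$. One obtains a tensor $E'$ with $E'(L',\cdot)=0$.

The tensor $E'$ is a smooth function of $(x,g_2,d\varphi)$ that reduces to $E$
at $(x,g_1,du)$. One has $\nabla'_{L'}d\varphi=0$ and $\nabla_Ldu=0$. Since
$g_2\to g_1$ in $\Con^1$, the derivatives of the components of $d\varphi$ along
$L'$ converge to those of $du$ along $L$. Hence
\[
E'=E+o(1),\qquad\nabla'_{L'}E'=\nabla_LE+o(1).
\]

Set $H=[a\rho]E'$. By Lemma~\ref{lem: phase},
$L'(Y^B/\eps)=[\gamma^{AB}\d_A\psi]+o(1)$. With~\eqref{eq: transport} one finds
\[
\nabla'_{L'}H+\tfrac12(\Box_{g_2}\varphi)H=[W]+o(1),\qquad
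W=\rho\,(\dot aE+a\nabla_LE).
\]
One also has $\frac18|H|_{g_2}^2d\varphi^2=I[\rho^2]du^2+o(1)$, which cancels
the second term in~\eqref{eq: Ric g2}. Denote by $\vartheta$ the phase variable
of the wave. The tensor $T$ of Corollary~\ref{cor: wave}, for the subsolution
$g_2$, is then
\begin{equation}\label{eq: final T}
T=T_1+[\beta]B-[W]\cos\vartheta+o(1).
\end{equation}

We check that $T>0$. By~\eqref{eq: E}, $\nabla_LE$ is supported in $s\geq1/2$,
where $\rho\leq2C_0$. Thus $\rho a\nabla_LE=O(r)$. By~\eqref{eq: E B}
and~\eqref{eq: domination},
\[
\pm\rho\,\dot aE\leq\beta B+O(r^3)\Id.
\]
With~\eqref{eq: T1} this gives $T\geq(m_0-O(r)-o(1))\Id$ in $Q$. Hence $T>0$
for $r$ and $\eps_2$ small. Corollary~\ref{cor: wave}, with parameter $\eps_3$,
provides the subsolution $g_3$. For $\eps_1$, $\eps_2$ and $\eps_3$ small, it
is as close as one wishes to $g$ in $\Con^0$, and in $\Con^2$ outside $Q$.

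\subsection{Conclusion of the proof}

It remains to prove~\eqref{eq: local goal}. We use that $\int[f]\to\int\bar f$
as $\eps\to0$, for a continuous profile $f$ with compact support.

By Lemma~\ref{lem: cell}, $\ovl{\rho^p}\leq(C_0/s)^{p-2}$. The first two
perturbations are small in $\Con^1$. Up to an arbitrarily small error, one thus
has
\[
\int_Q|\d(g_3-g)|^p\leq C\int_Qa^p\,\ovl{\rho^p}
\leq C\nu^pr^d\int_0^1s^{2-p}\,ds.
\]
The last integral is finite \emph{because $p<3$}. This gives the first estimate
in~\eqref{eq: local goal}.

The tensor $\Ric(g_3)$ is arbitrarily close to~\eqref{eq: final T}, evaluated
at $\vartheta=\varphi/\eps_3$. In $\Sigma$ one has
$|\Ric(g_3)|\leq O(1)+CP+C[\beta]$. The integral over $\Sigma$ of
$(O(1)+CP)^q$ tends to $0$ with $\kappa$, for fixed $r$. For the last term,
\[
\int_Q\ovl{\beta^q}\leq C\Big(\frac\nu{r\ell^2}\Big)^q\ell^2\cdot\ell r^d
=C\nu^qr^{d-q}\ell^{3-p}.
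\]
This tends to $0$ with $\ell$, again \emph{because $p<3$}. The contribution of
$\Sigma$ to the second integral in~\eqref{eq: local goal} is therefore
arbitrarily small.

In $Q\setminus\Sigma$, the functions $\beta$ and $\dot a$ vanish. There one has
\[
\Tr\Ric(g_3)=\tau_0-I\,\Tr(du^2)+O(r).
\]
On the set $\{|u|,|Y|\leq r,\ |z|\leq r/2\}$ one has $I=\nu^2/4+O(r)$, so
$I\Tr(du^2)\geq\tau_0/(4d)-O(r)$. This set fills a fixed fraction of $Q$. The
second estimate in~\eqref{eq: local goal} follows for $r$ small. This proves
Proposition~\ref{prop: reduction}.
\hfill\qedsymbol

\section{Defect measures, necessary condition and the Vlasov equation}
\label{sec: measures}

\subsection{The necessary condition}

We use the following result of G\'erard~\cite{Gerard} and Tartar~\cite{Tartar}.
Let $(w_n)$ be vector valued, with $w_n\rightharpoonup0$ in $L^2(\Omega)$.
After extraction, there is a nonnegative Hermitian matrix of measures $M$ on
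$\Omega\times\mathbb S^{d-1}$ such that
\[
(Aw_n,w_n)_{L^2}\to\int\Tr\big(\sigma(A)\,dM\big)
\]
for every compactly supported classical pseudo-differential operator $A$ of
order zero, with principal symbol $\sigma(A)$. Moreover, $\sigma(D)M=0$ for
every first-order differential operator $D$ with smooth coefficients such that
$Dw_n\to0$ in $H^{-1}_{\rm loc}$.

The next proposition is a $W^{1,p}$ version of the algebraic results
of~\cite{Burnett,GW}.

\begin{proposition}\label{prop: necessary}
Let $d\geq3$ and $2<p<\infty$. If $g$ is a $W^{1,p}$-limit of vacuum metrics on
$\Omega$, then \eqref{eq: EV1} holds for a nonnegative measure $\mu$ supported
in $\{\p_g=0\}$. In particular, $R(g)=0$ and $\Ric(g)\geq0$.
\end{proposition}

\begin{proof}
Write~\eqref{eq: difference} for the vacuum metrics $g+h_n$. The tensors
$\mathsf C_n$ tend to $0$ weakly in $L^p$. Replacing $(g+h_n)^{-1}$ by $g^{-1}$
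in their definition changes them by $o(1)$ in $L^p$.

The linear terms in~\eqref{eq: difference} tend weakly to $0$ in $W^{-1,p}$. By
the equation they are bounded in $L^{p/2}$, so they tend to $0$ strongly in
$W^{-1,p/2}$. Since $p>2$, they tend to $0$ in $H^{-1}_{\rm loc}$, by
interpolation if $p<4$. Thus $D\Ric_g(h_n)\to0$ in $H^{-1}_{\rm loc}$.

Let $M$ be a defect measure of $w_n=\d h_n$. As $w_n$ is a gradient, the
density of $M$ with respect to its trace is a finite sum of terms
$(\xi\otimes H)(\xi\otimes H)^*$. Each tensor $H$ is in the kernel of the
symbol of $D\Ric_g$, that is,
\begin{equation}\label{eq: kernel}
\p_gH=\xi\otimes X+X\otimes\xi-\tau\,\xi^2,
\quad\text{where }X_b=\xi^aH_{ab}\text{ and }\tau=\tr_gH.
\end{equation}
The real and imaginary parts of $H$ contribute separately to real quadratic
forms, so one may assume that $H$ is real.

In the limit, \eqref{eq: difference} expresses $\Ric(g)$ as the integral in
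$\xi$ of
$\mathcal Q_{ab}=\mathsf C^c_{ae}\mathsf C^e_{cb}-\mathsf C^c_{ce}\mathsf C^e_{ab}$,
where $\mathsf C^c_{ab}=\frac12(\xi_aH^c_b+\xi_bH^c_a-\xi^cH_{ab})$. Expanding
and using~\eqref{eq: kernel}, one finds
\[
4\mathcal Q_{ab}=(|H|_g^2-\tau^2)\xi_a\xi_b-2\p_gH_{ac}H^c_b+2X_aX_b.
\]
If $\p_g\neq0$, then $H=\xi\otimes Z+Z\otimes\xi$ for some $Z$, and
substitution gives $\mathcal Q=0$. If $\p_g=0$, then $X=\tau\xi/2$ and
$4\mathcal Q=(|H|_g^2-\tau^2/2)\xi^2$. In a null frame adapted to $\xi$, the
number $|H|_g^2-\tau^2/2$ is the sum of the squares of the transverse
components of $H$. It is thus nonnegative, and the result follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: char}}

Proposition~\ref{prop: necessary} shows that (1) implies (2). Assume (2) and
consider a point of $\Omega$, taken as the origin.

Choose $S_0>0$ trace free for $g(0)$. Choose an algebraic curvature tensor
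$\mathsf R$ with Ricci contraction $S_0$, and set
$(k_0)_{ab}=-\frac13\mathsf R_{acbe}x^cx^e$. Then $D\Ric_g(k_0)=S_0$ and
$DR_g(k_0)=0$ at the origin. On the ball of radius $\varrho$, solve
\[
\LL_gv=-|\det g|^{1/2}DR_g(k_0)
\]
with zero boundary values, by Lemma~\ref{lem: invert}. The rescaled Schauder
estimate gives $\|v\|_{\Con^2}=O(\varrho)$. For $\varrho$ small and fixed,
$k=k_0+k_g(v)$ thus satisfies $DR_g(k)=0$ and $D\Ric_g(k)>0$ on the closed
ball.

One has $R(g+\eps k)=O(\eps^2)$. By the implicit function theorem and elliptic
regularity, there is a smooth $v_\eps$, of size $O(\eps^2)$ in
$\Con^{2,\alpha}$, such that $g_\eps=g+\eps k+k_g(v_\eps)$ has zero scalar
curvature. Moreover,
\[
\Ric(g_\eps)=\Ric(g)+\eps D\Ric_g(k)+O(\eps^2)>0
\]
for $\eps>0$ small. The $g_\eps$ are thus subsolutions on the ball, and they
converge to $g$ in $\Con^2$. Apply Theorem~\ref{thm: approx} to $g_\eps$ with
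$\delta=\eps$. The resulting vacuum metrics are bounded in $W^{1,p}$ and
converge uniformly to $g$.
\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm: fail}}

We show that a subsolution can oscillate rapidly in time, whereas the moments
of a Vlasov field cannot.

Let $g$ be a subsolution. On a small ball $U$, take a function $t$ with $dt$
timelike. Take a nonzero symmetric tensor $S\in\Con_c^\infty(U)$ such that
$\tr_gS=0$, $S(\nabla t,\cdot)=0$ and $\Ric(g)\pm S>0$.
Corollary~\ref{cor: matter} gives subsolutions $g_\eps\to g$ in $\Con^1$ with
\[
\Ric(g_\eps)=\Ric(g)+S\cos(t/\eps)+o(1).
\]
By Theorem~\ref{thm: approx}, each $g_\eps$ is a $W^{1,p}$-limit of vacuum
metrics. It suffices to prove that $g_\eps$ does not solve the
Einstein--massless Vlasov system for $\eps$ small.

Suppose that it does along a sequence $\eps\to0$, with measures $\mu_\eps$. The
Euclidean trace of~\eqref{eq: EV1} shows that their masses are bounded. Denote
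by $\langle\cdot,\cdot\rangle$ the Euclidean product of matrices. As $dt$ is
timelike, $g^{-1}(dt,\xi)$ does not vanish on the null cone over $U$. There is
thus a symbol $b$, homogeneous of degree one and compactly supported in $x$,
such that
\[
2g^{-1}(dt,\xi)\,b(x,\xi)=\langle S,\xi^2\rangle
\]
in a conic neighborhood of this cone. Set $a_\eps=\eps\sin(t/\eps)\,b$. On
$\supp\mu_\eps$ one has
\[
\{\p_{g_\eps},a_\eps\}=\cos(t/\eps)\langle S,\xi^2\rangle+o(1).
\]
Equations~\eqref{eq: EV2} and~\eqref{eq: EV1} then give
\[
0=\int\cos(t/\eps)\,\langle S,\Ric(g_\eps)\rangle\,d\mathrm{vol}_{g_\eps}+o(1)
=\frac12\int|S|^2\,d\mathrm{vol}_g+o(1),
\]
a contradiction.
\hfill\qedsymbol

\end{document}
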